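\documentclass[final,leqno]{siamltex}

\usepackage{amsfonts,amsmath,latexsym,amssymb}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}

\newcommand{\thm}[1]{Theorem~\ref{#1}}
\newcommand{\lem}[1]{Lemma~\ref{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\pv}{\mathrm{p.v.}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\re}{Re}

\title{Dissipative SQG and the energy class: energy equality and regularity of all weak solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The regularity theory of the critical surface quasi-geostrophic equation applies to weak solutions that obey level set energy inequalities, such as vanishing viscosity limits. We prove that no such selection is needed: every distributional solution in $L^2_tH^{1/2}_x$ satisfies the energy equality and is smooth for positive times. The same holds for logarithmically supercritical dissipation under an Osgood condition. For every supercritical power of the Laplacian we construct a force in the dual of the energy space for which the energy equality fails.
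\end{abstract}

\section{Introduction}

The dissipative surface quasi-geostrophic (SQG) equation
\begin{equation}\label{sqg-intro}
\p_t\theta+u\cdot\n\theta+\Lambda^{2\alpha}\theta=f,\qquad u=R^\perp\theta=\n^\perp\Lambda^{-1}\theta,\qquad \Lambda=(-\Delta)^{1/2},
\end{equation}
is a standard two dimensional model for the equations of three dimensional fluids (see Constantin, Majda, and Tabak \cite{cmt}). Resnick \cite{resnick} constructed global weak solutions in the energy class $L^\infty_tL^2_x\cap L^2_tH^\alpha_x$ by the Galerkin method. Without force, smooth data produce global smooth solutions in the subcritical case $\alpha>1/2$, see \cite{cw99,resnick}, and in the critical case $\alpha=1/2$, by the theorems of Kiselev, Nazarov, and Volberg \cite{knv} and of Caffarelli and Vasseur \cite{cv}. Dabkowski et al \cite{dksv} extended this to slightly supercritical dissipation, with symbols such as $|\xi|/\log|\xi|$.

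For data that are only square integrable, the known results concern selected solutions. The theorem of \cite{cv} assumes an energy inequality for each truncation $(\pm\theta-c)_+$. These inequalities pass to the limit along approximations that have a maximum principle. The Galerkin method has none, and an arbitrary weak solution comes with no approximation at all. Accordingly, the energy equality of Cheskidov and Dai \cite{cd} and the logarithmically supercritical regularity theorem of Miao and Xue \cite{mx} are stated for vanishing viscosity solutions. This leaves the counterparts of two classical questions about the Navier-Stokes equation. Does \emph{every} solution in the energy class satisfy
\begin{equation}\label{ee-intro}
\frac12\|\theta(t)\|_2^2+\int_s^t\|\Lambda^\alpha\theta\|_2^2\,dt'=\frac12\|\theta(s)\|_2^2+\int_s^t\langle f,\theta\rangle\,dt',
\end{equation}
and is every such solution smooth when $f=0$? Some restriction on the class is necessary, since Buckmaster, Shkoller, and Vicol \cite{bsv} constructed wild solutions of negative regularity.

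The usual route to \eqref{ee-intro} is to show that the energy flux through small scales vanishes. By the estimates of Constantin, E, and Titi \cite{cet} and Cheskidov et al \cite{ccfs}, this happens if $\theta$ has $1/3$ of a derivative in $L^3$; see \cite{aw,chae} for active scalars. The energy class, however, provides only $(2\alpha-1)/3$ derivatives in $L^3$. So the argument requires $\alpha\ge1$, and in the critical case it falls short by the whole of Onsager's exponent. The gap closes for bounded solutions, which is how \cite{cd} proceeds, but boundedness is obtained there from the level set inequalities.

In this paper we answer both questions. For \eqref{sqg-intro} with $0<\alpha<1$ the conclusions are as follows (see Theorems~\ref{t:energy}, \ref{t:smooth}, and \ref{t:sharp}):
\begin{itemize}
\item[-] If $\alpha\ge1/2$ and $f\in L^2_tH^{-\alpha}_x$, then every distributional solution in $L^2_tH^\alpha_x$, on the plane or on the torus, is strongly continuous in $L^2$ and satisfies \eqref{ee-intro};
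\item[-] If moreover $f=0$, then every such solution is smooth for $t>0$;
\item[-] If $\alpha<1/2$, then on the torus \eqref{ee-intro} fails for a bounded solution in the energy class, driven by a force that is arbitrarily small in $L^2_tH^{-\alpha}_x$.
\end{itemize}
Thus, the threshold for the energy equality is exactly $\alpha=1/2$. No energy inequality is assumed in the first two statements, and to our knowledge they are new in the subcritical range as well. We prove them for every symmetric jump operator whose kernel dominates $g(|z|)|z|^{-3}$ near the origin, where $g$ obeys two monotonicity conditions and $\int_0^1g(r)\,dr/r=\infty$. This is the Osgood condition under which \cite{dksv} treats smooth data.

The proof rests on the observation that dissipation fails to control the flux only where the amplitude is large. The flux of an entropy with linear growth is quadratic in the increments of $\theta$, rather than cubic, and for that the energy class suffices. More precisely, along a sequence of scales the mollified solution satisfies the SQG equation itself, with an error that tends to zero in $L^1$ (\lem{l:quiet}). We use the commutator identity of \cite{cet} here. Deducing a chain rule from $L^1$ convergence of a commutator is the method of DiPerna and Lions \cite{dl}, and bounded test functions were used in a similar way by Zhikov \cite{zhikov} for the Laplacian with a square integrable drift.

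To obtain regularity we need a maximum principle that tolerates errors in $L^1$. The moduli of continuity of \cite{knv,dksv} are propagated by examining a first point of contact, and such an argument is unstable under these errors. We integrate the excess over the modulus in both space variables instead, as in Kruzhkov's doubling of variables \cite{kruzhkov}. The other ingredients are adapted from the theory of smooth solutions. Moduli with a shrinking jump at the origin, and the absorption of the singular part of the Riesz kernel into dissipation, are due to Kiselev \cite{kiselev}. The damping of increments is a form of the nonlinear lower bound of Constantin and Vicol \cite{cvicol}; see also \cite{cczv,ctv}.

The supercritical examples are cascades of plane waves. At each step a weak shear, supplied by the force, turns one plane wave into another of higher frequency. Sawtooth shears were used by Drivas et al \cite{deij} to dissipate passive scalars, and forced cascades for the Euler and Navier-Stokes equations appear in \cite{bdl,cl,cp}. In our case the wave acts back on the shear and on itself, and both effects have to be small in the dual of the energy space. The resulting constraints are compatible for all $\alpha<1/2$, and the room between them closes at $\alpha=1/2$.

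Two consequences are recorded in Section~\ref{s:appl}. Weak solutions with $H^3$ data are unique in the whole energy class, and Galerkin approximations with $L^2$ data converge strongly, along subsequences, to solutions that are smooth for $t>0$. We do not claim uniqueness for $L^2$ data, and our supercritical examples do require a force.

\section{The energy class}

\subsection{Dissipation and Fourier analysis}\label{s:setting}

Let $X$ be either $\R^2$ or $\T^2=\R^2/2\pi\Z^2$. Functions on $\T^2$ are identified with periodic functions on $\R^2$, and $R^\perp$ annihilates constants. We write $z^\perp=(-z_2,z_1)$ and $\delta_z\phi(x)=\phi(x+z)-\phi(x)$. The dissipation is given by
\[
\cL\phi(x)=-\pv\int_{\R^2}\delta_z\phi(x)\,\mu(z)\,dz,
\]
where $\mu\ge0$ is even and $\int\min\{1,|z|^2\}\mu(z)\,dz<\infty$. Its symbol and its bilinear form are
\[
P(\xi)=\int_{\R^2}(1-\cos\xi\cdot z)\,\mu(z)\,dz,\qquad
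\cE(\phi,\psi)=\frac12\int_{\R^2}\int_X\delta_z\phi\,\delta_z\psi\,dx\,\mu(z)\,dz.
\]
The energy space $V\subset L^2(X)$ is the Hilbert space with norm $\|\phi\|_V^2=\|\phi\|_2^2+\cE(\phi,\phi)$. Since $P(\xi)\lesssim1+|\xi|^2$, we have $H^1\subset V$ and $V'\subset H^{-1}$. If $b$ is Lipschitz and $b(0)=0$, then
\begin{equation}\label{lip}
\|b(\phi)\|_V\le\|b'\|_\infty\|\phi\|_V.
\end{equation}

Until the end of Section~\ref{s:reg} we assume that
\begin{equation}\label{kernel}
\mu(z)\ge\frac{g(|z|)}{|z|^3}\quad\text{for }0<|z|\le1,
\end{equation}
where $g>0$ is nondecreasing on $(0,1]$, $r^{-1/4}g(r)$ is nonincreasing, and
\begin{equation}\label{osgood}
\int_0^1g(r)\,\frac{dr}{r}=\infty.
\end{equation}
In particular $g$ is continuous. A constant $g$ covers all positive multiples of $\Lambda^{2\alpha}$ with $1/2\le\alpha<1$, for which $V=H^\alpha$. The choice $g(r)=(4+\log\frac1r)^{-a}$ with $0<a\le1$ covers supercritical operators with symbols of order $|\xi|/\log^a|\xi|$.

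We have $g(r)\ge g(1)r^{1/4}$. Restricting the integral for $P$ to $|z|\le1/|\xi|$ we find
\begin{equation}\label{symbol}
P(\xi)\gtrsim|\xi|^{3/4}\quad\text{for }|\xi|\ge1,\qquad\text{and hence}\qquad V\subset H^{3/8}\subset L^3.
\end{equation}

Let $\chi$ be a smooth radial function, compactly supported in $\{|\xi|<1\}$, with $0\le\chi\le1$ and $\chi=1$ on $\{|\xi|\le1/2\}$. We set $\lambda_q=2^q$, and for $q\ge-1$ we denote by $\phi_{\le q}$ the image of $\phi$ under the multiplier $\chi(\xi/\lambda_{q+1})$. The Littlewood-Paley pieces are $\phi_{-1}=\phi_{\le-1}$ and $\phi_q=\Delta_q\phi=\phi_{\le q}-\phi_{\le q-1}$. We also write $\phi_{>q}=\phi-\phi_{\le q}$.

\begin{definition}\label{d:weak}
Let $0<T<\infty$ and $f\in L^2(0,T;V')$. A weak solution is a function $\theta\in L^2(0,T;V)$ such that
\begin{equation}\label{sqg}
\p_t\theta+\diver(u\theta)+\cL\theta=f,\qquad u=R^\perp\theta,
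\end{equation}
in the sense of distributions on $(0,T)\times X$.
\end{definition}

The product $u\theta$ is integrable, so $\p_t\theta\in L^1(0,T;H^{-3})$. We always take the representative of $\theta$ that belongs to $C([0,T];H^{-3})$. This defines $\theta(t)$ for every $t$, including $t=0$.

\subsection{Quiet scales}

A dimensional count suggests what to expect in the critical case. An oscillation of amplitude $a$ at scale $\ell$ carries energy flux of density $a^3/\ell$, and it dissipates at the rate $a^2/\ell$. Thus, dissipation controls the flux except in the region where $a$ is large. If the energy is replaced by an entropy with bounded derivative, then the flux is of order $a^2/\ell$ in that region too.

To make this precise, let $\eta\ge0$ be a smooth even function of unit mass supported in $\{|x|<1/2\}$. Let $\eta_\ell=\ell^{-2}\eta(\cdot/\ell)$ and $\phi^\ell=\eta_\ell*\phi$. If $\theta$ is a weak solution, then $\theta^\ell\in W^{1,1}(0,T;H^m)$ for every $m$, and
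\begin{equation}\label{moll}
\p_t\theta^\ell+u^\ell\cdot\n\theta^\ell+\cL\theta^\ell=f^\ell+e_\ell,\qquad u^\ell=R^\perp\theta^\ell,\qquad e_\ell=\diver\big(u^\ell\theta^\ell-(u\theta)^\ell\big).
\end{equation}

\begin{lemma}\label{l:quiet}
For every $\theta\in L^2(0,T;V)$ one has
\[
\liminf_{\ell\to0}\|e_\ell\|_{L^1((0,T)\times X)}=0.
\]
\end{lemma}
\begin{proof}
Let $\eta_{\ell,z}(x)=\eta_\ell(x)\eta_\ell(x-z)$. Expanding the product of increments, one checks that
\[
(u\theta)^\ell-u^\ell\theta^\ell=\frac12\int_{|z|<\ell}\eta_{\ell,z}*(\delta_zu\,\delta_z\theta)\,dz.
\]
We have $\|\n\eta_{\ell,z}\|_1\lesssim\ell^{-3}$ and $\|\delta_zu\|_2\le\|\delta_z\theta\|_2$. Hence, with $S(z)=\int_0^T\|\delta_z\theta\|_2^2\,dt$,
\[
\|e_\ell\|_{L^1((0,T)\times X)}\lesssim\ell^{-3}\int_{|z|<\ell}S(z)\,dz.
\]
Since $g(\ell)\le g(|z|)(\ell/|z|)^{1/4}$ for $\ell\ge|z|$, Fubini's theorem and \eqref{kernel} give
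\[
\int_0^1\|e_\ell\|_{L^1((0,T)\times X)}\,g(\ell)\,\frac{d\ell}{\ell}\lesssim\int_{|z|<1}S(z)\,\frac{g(|z|)}{|z|^3}\,dz\le2\int_0^T\cE(\theta,\theta)\,dt<\infty.
\]
The claim follows from \eqref{osgood}.
\end{proof}

For a given solution we fix a sequence of scales along which $e_\ell\to0$ in $L^1$, and we call these scales quiet. All limits $\ell\to0$ below are taken along this sequence.

\section{Energy equality}\label{s:energy}

We first derive the balance for all entropies of at most quadratic growth.

\begin{theorem}\label{t:energy}
Assume \eqref{kernel} and \eqref{osgood}, and let $\theta$ be a weak solution with $f\in L^2(0,T;V')$. Then $\theta\in C([0,T];L^2)$. If $\beta\in C^1(\R)$ has a Lipschitz derivative and $\beta(0)=\beta'(0)=0$, then for all $0\le s\le t\le T$,
\begin{equation}\label{chain}
\int_X\beta(\theta(t))\,dx+\int_s^t\cE(\theta,\beta'(\theta))\,dt'=\int_X\beta(\theta(s))\,dx+\int_s^t\langle f,\beta'(\theta)\rangle\,dt'.
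\end{equation}
In particular,
\begin{equation}\label{ee}
\frac12\|\theta(t)\|_2^2+\int_s^t\cE(\theta,\theta)\,dt'=\frac12\|\theta(s)\|_2^2+\int_s^t\langle f,\theta\rangle\,dt'.
\end{equation}
\end{theorem}

The order of limits matters in the proof. We remove the mollification first and the truncation second, and so the cubic flux never has to be estimated.

\begin{proof}
Let $I$ be the set of $t\in[0,T]$ for which $\theta(t)\in L^2$. It has full measure. Let $s,t\in I$, and suppose first that $\beta'$ is bounded. We multiply \eqref{moll} by $\beta'(\theta^\ell)$ and integrate. The transport term drops out, and we obtain
\[
\int_X\beta(\theta^\ell)\,dx\,\Big|_s^t+\int_s^t\cE(\theta^\ell,\beta'(\theta^\ell))\,dt'=\int_s^t\langle f^\ell,\beta'(\theta^\ell)\rangle\,dt'+\int_s^t\int_Xe_\ell\,\beta'(\theta^\ell)\,dx\,dt'.
\]
The last term tends to zero by \lem{l:quiet}. The first term converges because $\theta^\ell\to\theta$ in $L^2$ at the times $s$ and $t$. Next, $\theta^\ell\to\theta$ in $L^2(0,T;V)$ and $f^\ell\to f$ in $L^2(0,T;V')$, both strongly. The functions $\beta'(\theta^\ell)$ converge to $\beta'(\theta)$ in $L^2(0,T;L^2)$, and by \eqref{lip} they converge weakly in $L^2(0,T;V)$. This proves \eqref{chain} for bounded $\beta'$.

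For a general $\beta$ we define $\beta_M$ by $\beta_M(0)=0$ and $\beta_M'=\max\{-M,\min\{\beta',M\}\}$. As $M\to\infty$, we have $\beta_M'(\theta)\to\beta'(\theta)$ in $L^2(0,T;L^2)$, and again weakly in $L^2(0,T;V)$. Also $|\beta_M(\theta)|\lesssim\theta^2$ uniformly in $M$. So \eqref{chain}, and with it \eqref{ee}, holds for all $s,t\in I$.

By \eqref{ee}, $\|\theta(t)\|_2$ is bounded on $I$. Since $\theta\in C([0,T];H^{-3})$, it follows that $I=[0,T]$ and that $\theta$ is weakly continuous in $L^2$. Now \eqref{ee} shows that $\|\theta(t)\|_2$ is continuous, which gives strong continuity.
\end{proof}

The identities \eqref{chain} contain the level set inequalities assumed in \cite{cv}. We repeat the De Giorgi iteration of that paper for our class of kernels.

\begin{lemma}\label{l:bounded}
Let $\theta$ be a weak solution with $f=0$, and let $0<\tau\le\min\{1,T\}$. Then
\[
\|\theta(t)\|_\infty\lesssim\tau^{-3/2}\|\theta(0)\|_2\quad\text{for all }t\in[\tau,T].
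\]
\end{lemma}
\begin{proof}
For $M>0$ let $t_n=\tau(1-2^{-n})$, $v_n=(\theta-M(1-2^{-n}))_+$, and $U_n=\|v_n(t_n)\|_2^2$. Since $\delta_z\theta\,\delta_zv_n\ge(\delta_zv_n)^2$, \eqref{chain} implies
\[
\|v_n(t)\|_2^2+2\int_s^t\cE(v_n,v_n)\,dt'\le\|v_n(s)\|_2^2,\qquad s\le t.
\]
By the H\"older inequality and \eqref{symbol},
\[
\int_{t_n}^{t_{n+1}}\int_Xv_n^{8/3}\,dx\,dt\le\int_{t_n}^{t_{n+1}}\|v_n\|_2^{2/3}\|v_n\|_3^2\,dt\lesssim U_n^{4/3}.
\]
Where $v_{n+1}>0$ we have $v_n>2^{-n-1}M$. Therefore
\[
U_{n+1}\le\frac{2^{n+1}}{\tau}\int_{t_n}^{t_{n+1}}\|v_{n+1}\|_2^2\,dt\lesssim\frac{2^{5n/3}}{\tau M^{2/3}}\,U_n^{4/3}.
\]
If $M^2\ge C\tau^{-3}\|\theta(0)\|_2^2$ with $C$ large, then $U_n\le2^{-5n}\|\theta(0)\|_2^2$ by induction. For $t\ge\tau$ we have $\|(\theta(t)-M)_+\|_2^2\le U_n$ for all $n$, so $\theta(t)\le M$. The lower bound is proved in the same way.
\end{proof}

\section{Regularity of weak solutions}\label{s:reg}

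In this section $\theta$ is a weak solution with $f=0$. We fix $t_0\in(0,T)$. By \lem{l:bounded} there is an $M\ge g(1)$ such that $\|\theta(t)\|_\infty\le M$ on $[t_0,T]$.

\subsection{A modulus of continuity}

We will use two absolute constants, $L\ge2$ and $\kappa\in(0,1)$, which are chosen in the proof of \lem{l:step}. The Osgood condition enters here for the second time. It allows a modulus of very small slope to reach the height $2M$ within any prescribed distance.

\begin{lemma}\label{l:modulus}
For every $\rho\in(0,1/L]$ there is a continuous nondecreasing function $\omega$ on $[0,\infty)$, positive and of class $C^1$ on $(0,\rho)$, with the following properties. It equals $2M$ on $[\rho,\infty)$, the ratio $\omega(r)/\sqrt r$ is bounded and nonincreasing, and
\begin{equation}\label{slope}
r\omega'(r)\le\min\Big\{\kappa g(r),\ \frac12\omega(r)\Big\},\qquad0<r<\rho.
\end{equation}
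\end{lemma}
\begin{proof}
Let $\omega_0(r)=2M-\kappa\int_r^\rho g(s)\,ds/s$. Then $\omega_0(\rho)>2\kappa g(\rho)$, and $\omega_0(r)\to-\infty$ as $r\to0$ by \eqref{osgood}. Let $r_*\in(0,\rho)$ be the largest solution of $\omega_0(r)=2\kappa g(r)$. We put $\omega=\omega_0$ on $[r_*,\rho]$, $\omega(r)=\omega_0(r_*)\sqrt{r/r_*}$ on $[0,r_*]$, and $\omega=2M$ beyond $\rho$. The derivatives match at $r_*$. On $(r_*,\rho)$ we have $r\omega'=\kappa g\le\omega/2$. On $(0,r_*)$ we have
\[
r\omega'(r)=\frac12\omega(r)=\kappa g(r_*)\sqrt{r/r_*}\le\kappa g(r).
\]
This proves \eqref{slope}, and the remaining properties follow.
\end{proof}

\subsection{Improvement of the modulus}

We fix $\rho$ and $\omega$ as in \lem{l:modulus}.

\begin{definition}
We say that $\theta$ obeys $\omega$ with offset $\zeta$ from time $s$ on if
\[
\|\delta_h\theta(t)\|_\infty\le\omega(|h|+\zeta)\quad\text{for all }h\in\R^2\text{ and }s\le t\le T.
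\]
\end{definition}

With offset $\rho$ this holds from time $t_0$ on, since $\omega(\rho)=2M$. We now show that the offset can be halved after a short wait.

\begin{lemma}\label{l:step}
Let $0<\zeta_0\le\rho$ and $s\ge t_0$. If $\theta$ obeys $\omega$ with offset $\zeta_0$ from time $s$ on, then it obeys $\omega$ with offset $\zeta_0/2$ from time $s+\dfrac{\zeta_0/2}{\kappa g(\zeta_0/2)}$ on.
\end{lemma}
\begin{proof}
For $t\in[s,T]$, $x\in X$, and $h\in\R^2$ we define
\[
\zeta(t)=\max\big\{\zeta_0-\kappa g(\zeta_0/2)(t-s),\ \zeta_0/2\big\},\qquad r=|h|+\zeta(t),
\]
\[
w(t,x,h)=\delta_h\theta^\ell(t,x),\qquad F=w-\omega(r).
\]
Mollification preserves the hypothesis, so $F\le0$ at time $s$. Since $|w|\le2M$, we can have $F>0$ only if $r<\rho$. Moreover, $\omega(r)\ge\omega(\zeta_0/2)>0$ and $\theta^\ell\in C([s,T];H^2)$. Hence the functions $F_+(t)$ are supported in one compact subset of $X\times\R^2$.

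The vector field $Y=(u^\ell(x),\delta_hu^\ell(x))$ is divergence free in $(x,h)$, and $\delta_hu^\ell=R^\perp w$. Here and below $\cL$, $R^\perp$, $\delta_z$, and convolutions act on the variable $x$. With $\hat h=h/|h|$, equation \eqref{moll} becomes
\begin{equation}\label{Feq}
\p_tF+Y\cdot\n_{x,h}F=Q+\delta_he_\ell,\qquad Q=-\cL w-\omega'(r)\,\hat h\cdot R^\perp w-\omega'(r)\dot\zeta.
\end{equation}
We claim that for almost every $t$ and every $h\ne0$ with $r<\rho$,
\begin{equation}\label{claim}
\int_{\{x\,:\,F>0\}}Q\,dx\le0.
\end{equation}

Let us fix such $t$ and $h$. If $|z|\ge r/2$, then $\zeta_0\le2r\le4|z|$. So the hypothesis and the monotonicity of $\omega(r)/\sqrt r$ give
\begin{equation}\label{far}
\|\delta_z\theta^\ell\|_\infty\le\omega(5|z|)\le\omega(r)\sqrt{5|z|/r},\qquad|z|\ge r/2.
\end{equation}

We first split the velocity. With $K(z)=z^\perp/(2\pi|z|^3)$ we define the operator $T_r$ by
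\[
R^\perp\phi=\int_{\R^2}K(z)\chi(z/r)\,\delta_z\phi\,dz+T_r\phi.
\]
Its kernel is $K_r=K(1-\chi(\cdot/r))$. The gradient $\n K_r$ has mean zero, vanishes for $|z|<r/2$, and is bounded by $C|z|^{-3}$. Thus $\n T_r\phi=-\int\n K_r(z)\,\delta_z\phi\,dz$. This is an identity between Fourier multipliers, so it holds on $\T^2$ as well as on $\R^2$. By \eqref{far},
\begin{equation}\label{Tr}
|T_rw|\le|h|\,\|\n T_r\theta^\ell\|_\infty\le C_1\omega(r),
\end{equation}
where $C_1$ is an absolute constant.

Next we extract damping from the dissipation. Let $\psi$ be a smooth radial probability density supported in $\{1/2\le|z|\le1\}$. We set
\[
R=Lr\le1,\qquad\psi_R=R^{-2}\psi(\cdot/R),\qquad a=\frac{g(r)}{R\,\|\psi\|_\infty}.
\]
Since $\n\psi_R$ has mean zero, \eqref{far} implies
\begin{equation}\label{avg}
|\psi_R*w|\le|h|\,\|\n\psi_R*\theta^\ell\|_\infty\le\sqrt{5/L}\,\|\n\psi\|_1\,\omega(r)\le\frac12\omega(r),
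\end{equation}
provided $L\ge20\|\n\psi\|_1^2$. This fixes $L$.

Now consider the kernel
\[
j(z)=\mu(z)-a\psi_R(z)-\omega'(r)\,\hat h\cdot K(z)\chi(z/r).
\]
The two subtracted terms have disjoint supports. On the support of the first one $r\le|z|\le R$, and so $a\psi_R\le g(r)R^{-3}\le\mu(z)$. On the support of the second one $|z|<r$, and \eqref{slope} gives
\[
\omega'(r)|K(z)|\le\frac{g(r)}{r}\,\frac1{|z|^2}\le\frac{g(|z|)}{|z|^3}\le\mu(z).
\]
Hence $j\ge0$. As $\delta_zw=\delta_zF$, we can write
\[
Q=\pv\int\delta_zF\,j(z)\,dz+\Big[a(\psi_R*w-w)-\omega'(r)\,\hat h\cdot T_rw-\omega'(r)\dot\zeta\Big].
\]
On $\{F>0\}$ we have $w>\omega(r)$. Also $|\dot\zeta|\le\kappa g(\zeta_0/2)\le\kappa g(r)$. By \eqref{slope}, \eqref{Tr}, and \eqref{avg}, the bracket on this set is at most
\[
\frac{g(r)\omega(r)}{r}\Big(-\frac1{2L\|\psi\|_\infty}+C_1\kappa+\frac\kappa2\Big).
\]
We choose $\kappa$ so that this is negative. For the integral term we note that $1_{\{F>0\}}\delta_zF\le\delta_zF_+$. Since $j\ge0$, for every $\varepsilon>0$ we obtain
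\[
\int_{\{F>0\}}\int_{|z|>\varepsilon}\delta_zF\,j(z)\,dz\,dx\le\int_{|z|>\varepsilon}j(z)\int_X\delta_zF_+\,dx\,dz=0.
\]
The function $w$ has bounded derivatives in $x$, so the principal value converges uniformly. The set $\{F>0\}$ has finite measure. Letting $\varepsilon\to0$ we arrive at \eqref{claim}.

We multiply \eqref{Feq} by $1_{\{F>0\}}$ and integrate. The transport term vanishes because $F_+$ is Lipschitz and compactly supported. In view of \eqref{claim},
\[
\int_{\R^2}\int_XF_+(t)\,dx\,dh\le2\pi\rho^2\,\|e_\ell\|_{L^1((0,T)\times X)},\qquad s\le t\le T.
\]
Along the quiet scales the right hand side tends to zero, while $\theta^\ell(t)\to\theta(t)$ in $L^2$. By Fatou's lemma, $\delta_h\theta(t,x)\le\omega(|h|+\zeta(t))$ for almost all $(x,h)$. By the continuity of translations in $L^2$, this holds for every $h$ and almost every $x$. Replacing $h$ by $-h$ gives the bound from below.
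\end{proof}

\subsection{Smoothness}

Iterating \lem{l:step} removes the offset altogether, and after that the equation is subcritical. The final bootstrap is of the kind used by Constantin and Wu \cite{cw08}.

\begin{theorem}\label{t:smooth}
Assume \eqref{kernel} and \eqref{osgood}. Then every weak solution with $f=0$ belongs to $C^\infty((0,T];H^m(X))$ for all $m$.
\end{theorem}
\begin{proof}
We apply \lem{l:step} successively with $\zeta_0=2^{-n}\rho$, $n\ge0$, starting at time $t_0$. The total waiting time is
\[
\sum_{n\ge1}\frac{2^{-n}\rho}{\kappa g(2^{-n}\rho)}\le\frac{2\rho^{3/4}}{\kappa g(1)}.
\]
After this time $\|\delta_h\theta(t)\|_\infty\le\omega(|h|)\lesssim|h|^{1/2}$. Since $t_0$ and $\rho$ can be taken arbitrarily small, $\theta$ is bounded in $C^{1/2}\cap L^2$ on $[t_1,T]$ for every $t_1>0$. On this interval, with constants depending on $\theta$ and $t_1$,
\begin{equation}\label{holder}
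\|\theta_q\|_\infty+\|u_q\|_\infty\lesssim\lambda_q^{-1/2},\qquad q\ge-1.
\end{equation}

Let $q\ge3$ and $p=q-3$. The operator $\Delta_q$ annihilates $\theta_{\le p}$ and $u_{\le p}\theta_{\le p}$. Denoting its kernel by $\Phi_q$, we obtain
\[
\begin{split}
\Delta_q\diver(u\theta)-u_{\le p}\cdot\n\theta_q={}&\int_{\R^2}\n\Phi_q(z)\cdot\delta_{-z}u_{\le p}(x)\,\theta_{>p}(x-z)\,dz\\
&+\Delta_q(u_{>p}\cdot\n\theta_{\le p})+\diver\Delta_q(u_{>p}\theta_{>p}).
\end{split}
\]
By \eqref{holder} and $\|u_{>p}\|_2\le\|\theta_{>p}\|_2$, the $L^2$ norm of the right hand side is at most a constant times
\[
\big(\|\n u_{\le p}\|_\infty+\|\n\theta_{\le p}\|_\infty+\lambda_q\|\theta_{>p}\|_\infty\big)\|\theta_{>p}\|_2\lesssim\lambda_q^{1/2}\|\theta_{>p}\|_2.
\]
We test the equation for $\theta_q$ against $\theta_q$. Using \eqref{symbol} and Young's inequality we find
\[
\frac{d}{dt}\|\theta_q\|_2^2+c\lambda_q^{3/4}\|\theta_q\|_2^2\lesssim\lambda_q^{1/4}\|\theta_{>q-3}\|_2^2.
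\]
Suppose that $\|\theta_{>q}\|_2\lesssim\lambda_q^{-m}$ on $[t_1,T]$ for every $t_1>0$. Then Gr\"onwall's inequality gives $\|\theta_q\|_2\lesssim\lambda_q^{-m-1/4}$ on $[2t_1,T]$, and so the same statement holds for $m+1/4$. It is true for $m=0$. Hence $\theta$ is bounded in every $H^m$ away from $t=0$. Since $\cL$ maps $H^{m+2}$ to $H^m$, smoothness in time follows from the equation.
\end{proof}

\subsection{Application to uniqueness and to the Galerkin method}\label{s:appl}

Weak-strong uniqueness is normally proved for weak solutions that satisfy the energy inequality. That assumption can now be dropped.

\begin{corollary}
Let $\theta$ and $\bar\theta$ be weak solutions with $f=0$ and $\theta(0)=\bar\theta(0)$. If $\n\bar\theta\in L^1(0,T;L^\infty)$, or if $\theta(0)\in H^3$, then $\theta=\bar\theta$.
\end{corollary}
\begin{proof}
Both solutions are smooth for $t>0$, and there
\begin{equation}\label{diff}
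\frac{d}{dt}\|\theta-\bar\theta\|_2^2\le2\|\n\bar\theta\|_\infty\|\theta-\bar\theta\|_2^2.
\end{equation}
Both are continuous in $L^2$ at $t=0$, so the first claim follows. For $H^3$ data the standard energy method gives a solution that is bounded in $H^3$ on a short time interval. Both $\theta$ and $\bar\theta$ coincide with it, and \eqref{diff} applies on the rest of $[0,T]$.
\end{proof}

Now let $X=\T^2$ and $\theta_0\in L^2$. Let $\Pi_n$ be the projection onto the frequencies $|\xi|\le n$, and let $\theta^{(n)}=\Pi_n\theta^{(n)}$ solve
\[
\p_t\theta^{(n)}+\Pi_n\big(R^\perp\theta^{(n)}\cdot\n\theta^{(n)}\big)+\cL\theta^{(n)}=0,\qquad\theta^{(n)}(0)=\Pi_n\theta_0.
\]

\begin{corollary}
Every subsequence of $\theta^{(n)}$ has a further subsequence that converges strongly in $L^2(0,T;V)$, and strongly in $L^2$ at each time, to a solution that is smooth for $t>0$.
\end{corollary}
\begin{proof}
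We have
\begin{equation}\label{gal}
\|\theta^{(n)}(t)\|_2^2+2\int_0^t\cE(\theta^{(n)},\theta^{(n)})\,dt'=\|\Pi_n\theta_0\|_2^2,
\end{equation}
and each Fourier coefficient is Lipschitz in time uniformly in $n$. The embedding $V\subset L^2$ is compact by \eqref{symbol}. So a subsequence converges weakly in $L^2$ at each time, weakly in $L^2(0,T;V)$, and strongly in $L^2(0,T;L^2)$. The limit $\theta$ is a weak solution with datum $\theta_0$, and \thm{t:smooth} applies to it. By \eqref{ee}, the left hand side of \eqref{gal} converges to the same expression for $\theta$. Hence the convergence is strong.
\end{proof}

\section{Examples in the supercritical range}\label{s:ex}

In this section $X=\T^2$ and $\cL=\Lambda^{2\alpha}$ with $0<\alpha<1/2$. Weak solutions are understood as in Definition~\ref{d:weak}, with $V=H^\alpha$.

\subsection{One step of a cascade}

Let $k_0=(1,0)$ and $k_{n+1}=k_n+k_n^\perp$. Then $|k_n|=2^{n/2}$. Since $k_{n+2}=2k_n^\perp$, both components of $k_n$ are divisible by $2^{\lfloor n/2\rfloor}$. The plane waves $\cos(k_n\cdot x)$ are steady states of the inviscid equation. We connect each of them to the next one, in a time shorter than its dissipation time and with a small error. As in \cite{iv}, the argument uses the fact that a Fourier multiplier acts on a modulated wave almost as multiplication by a number.

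\begin{lemma}\label{l:cascade}
There is a $\delta>0$ such that for all large $n$ the following holds with $\lambda=|k_n|$ and $\tau=\lambda^{-2\alpha-\delta}$. There exists a smooth function $\theta$ on $[0,\tau]\times\T^2$, equal to $\cos(k_n\cdot x)$ near $t=0$ and to $\cos(k_{n+1}\cdot x)$ near $t=\tau$, such that $|\theta|\le2$, all frequencies of $\theta$ have modulus at least $\lambda^{2\alpha}$, and
\begin{equation}\label{cost}
\int_0^\tau\Big(\|\theta\|_{H^\alpha}^2+\|\p_t\theta+R^\perp\theta\cdot\n\theta\|_{H^{-\alpha}}^2\Big)dt\lesssim\lambda^{-\delta}.
\end{equation}
\end{lemma}
\begin{proof}
Since $(1+\alpha)^2-3\alpha(2-\alpha)=(1-2\alpha)^2>0$, we can fix $\nu$ with
\begin{equation}\label{window}
2\alpha<\frac{3\alpha}{1+\alpha}<\nu<\frac{1+\alpha}{2-\alpha}<1.
\end{equation}
The outer inequalities hold because $\alpha<1/2$. We put
\[
J=2^{\lfloor(1-\nu)n/2\rfloor},\qquad N=\lambda/J\in[\lambda^\nu,2\lambda^\nu],\qquad\sigma=\lambda^{-2\delta},
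\]
where $\delta>0$ will be chosen small. The sign $\lessapprox$ denotes an inequality up to a factor $C\lambda^{C\delta}$, with $C$ absolute.

The vector $k_n^\perp/J$ has integer components, and we work with functions of the two angles
\[
y=k_n\cdot x,\qquad z=J^{-1}k_n^\perp\cdot x.
\]
The map $x\mapsto(y,z)$ preserves the measure of $\T^2$. The frequency of $e^{i(ly+jz)}$ has modulus $N(J^2l^2+j^2)^{1/2}$. It is at least $\lambda$ if $l\ne0$, and at least $N$ unless $l=j=0$. Let $G$ be the multiplier $(J^2l^2+j^2)^{-1/2}$. For mean zero functions of $(y,z)$ the chain rule gives
\begin{equation}\label{bracket}
R^\perp\phi\cdot\n\psi=\lambda\{G\phi,\psi\},\qquad\{\phi,\psi\}=\p_y\phi\,\p_z\psi-\p_z\phi\,\p_y\psi.
\end{equation}

We choose two smooth $2\pi$-periodic functions $A$ and $W$ of $z$, whose derivatives of order $m$ are $O(\sigma^{-m})$. The envelope $A$ takes values in $[0,1]$, equals $1$ for $|z|\le\pi-2\sigma$, and vanishes for $\pi-\sigma\le|z|\le\pi$. The sawtooth $W$ is odd and equals $z$ for $|z|\le\pi-\sigma$. We also choose smooth functions $p,s:[0,\tau]\to[0,1]$, constant near $0$ and $\tau$, whose derivatives of order $m$ are $O(\tau^{-m})$. The function $p$ rises from $0$ to $1$ on the first third of the interval, equals $1$ on the middle third, and returns to $0$ on the last third. The function $s$ rises from $0$ to $1$ on the middle third.

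The wave is defined by
\[
\vartheta=\re(a\,e^{iy}),\qquad a(t,z)=(1-p+pA(z))\,e^{isJz},\qquad|z|\le\pi.
\]
At each time either $p=1$ or $sJ$ is an integer, so $a$ is smooth and periodic. Clearly, $\vartheta=\cos y$ near $t=0$, and $\vartheta=\cos(y+Jz)=\cos(k_{n+1}\cdot x)$ near $t=\tau$. Furthermore,
\begin{equation}\label{at}
\p_ta=\dot p\,(A-1)e^{isJz}+i\dot sJWa.
\end{equation}

Let us show that $\vartheta$ is nearly an eigenfunction of $G$. Let $\Gamma(\xi)=(J^2+\xi^2)^{-1/2}$ and $\gamma=\Gamma(sJ)\le J^{-1}$. Then
\[
G\vartheta=\gamma\vartheta+\re(b\,e^{iy}),\qquad b=p\sum_{j\in\Z}\big(\Gamma(j)-\Gamma(sJ)\big)\hat A(j-sJ)\,e^{ijz},
\]
where $\hat A(\xi)=\frac1{2\pi}\int_{-\pi}^\pi A(z)e^{-i\xi z}\,dz$. We have $|\Gamma'|\le J^{-2}$ and $|\hat A(\xi)|\lesssim\sigma^{-4}(1+|\xi|)^{-4}$. Therefore
\begin{equation}\label{b}
|b|+|\p_zb-isJb|\lessapprox J^{-2}.
\end{equation}

We now define the shear. Let $|D|$ be the multiplier $|j|$ on functions of $z$. Let $\Psi(t,z)$ have mean zero, with
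\[
\p_z\Psi=\frac{\dot s}{N}\,(1+\gamma|D|)W,\qquad\text{and put}\qquad\Theta=|D|\Psi,\qquad\theta=\vartheta+\Theta.
\]
Thus $G\Theta=\Psi$. The term $\gamma|D|W$ compensates for the advection of $\Theta$ by the wave. Indeed,
\begin{equation}\label{shear}
\lambda(\p_z\Psi-\gamma\,\p_z\Theta)=\dot sJ(1-\gamma^2|D|^2)W=\dot sJ(W+\gamma^2W'').
\end{equation}
The function $\Theta$ vanishes outside the middle third of $[0,\tau]$. Since $\|W\|_{H^3}\lessapprox1$,
\begin{equation}\label{Theta}
|\Theta|+|\p_z\Theta|+\tau|\p_t\Theta|\lessapprox\frac1{N\tau}\lessapprox\lambda^{2\alpha-\nu}.
\end{equation}
For small $\delta$ and large $n$ it follows from \eqref{window} that $|\Theta|+|\p_z\Theta|\le1$ and $\sigma^{-1}\le J$. So $|\theta|\le2$ and $|\n\theta|\lesssim\lambda$. By interpolation,
\[
\int_0^\tau\|\theta\|_{H^\alpha}^2\,dt\lesssim\tau\lambda^{2\alpha}=\lambda^{-\delta}.
\]
As $\theta$ has mean zero, its frequencies have modulus at least $N\ge\lambda^{2\alpha}$.

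It remains to estimate the error. We have $\{\Psi,\Theta\}=0$ and
\[
\{\Psi,\vartheta\}+\{G\vartheta,\Theta\}=\re\Big(ie^{iy}\big[(\gamma a+b)\,\p_z\Theta-a\,\p_z\Psi\big]\Big).
\]
When we add \eqref{at} and use \eqref{bracket} and \eqref{shear}, the terms containing $\dot sJWa$ cancel. We are left with $\p_t\theta+R^\perp\theta\cdot\n\theta=E_1+E_2+E_3+E_4$, where
\begin{align*}
E_1&=\dot p\,(A-1)\cos(y+sJz), & E_2&=\re\Big(ie^{iy}\big[\lambda b\,\p_z\Theta-\dot sJ\gamma^2W''a\big]\Big),\\
E_3&=\p_t\Theta, & E_4&=\lambda\{\re(b\,e^{iy}),\vartheta\}.
\end{align*}

The frequencies of $E_1$ and $E_2$ are at least $\lambda$. We have $\|E_1\|_2^2\lesssim\sigma\tau^{-2}$, and \eqref{b} and \eqref{Theta} give $|E_2|\lessapprox(J\tau)^{-1}$. Hence
\[
\int_0^\tau\|E_1\|_{H^{-\alpha}}^2\,dt\lesssim\frac{\sigma}{\tau\lambda^{2\alpha}}=\lambda^{-\delta},\qquad
\int_0^\tau\|E_2\|_{H^{-\alpha}}^2\,dt\lessapprox\frac1{J^2\tau\lambda^{2\alpha}}\lessapprox\lambda^{-2(1-\nu)}.
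\]
The terms $E_3$ and $E_4$ have mean zero, so their frequencies are at least $N$. By \eqref{Theta},
\[
\int_0^\tau\|E_3\|_{H^{-\alpha}}^2\,dt\lessapprox N^{-2-2\alpha}\tau^{-3}\lessapprox\lambda^{6\alpha-2\nu(1+\alpha)}.
\]
To estimate $E_4$ we note that the bracket does not change if $\p_z$ is replaced by $\p_z-sJ\p_y$. Since $|\p_za-isJa|\le|A'|$, \eqref{b} yields
\[
|E_4|\le\lambda\big(|b|\,|A'|+|\p_zb-isJb|\big)\lessapprox\lambda J^{-2}=N^2/\lambda.
\]
Consequently,
\[
\int_0^\tau\|E_4\|_{H^{-\alpha}}^2\,dt\lessapprox\tau N^{4-2\alpha}\lambda^{-2}\lessapprox\lambda^{2\nu(2-\alpha)-2(1+\alpha)}.
\]
By \eqref{window}, the exponents obtained for $E_2$, $E_3$, and $E_4$ are negative, and they do not depend on $\delta$. So \eqref{cost} holds if $\delta$ is small enough.
\end{proof}

\subsection{Failure of the energy equality}

Performed one after another, these steps carry the energy of the wave to infinite frequency in finite time.

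\begin{theorem}\label{t:sharp}
Let $0<\alpha<1/2$ and $\varepsilon>0$. There exist $T_*\in(0,1)$, a force with $\|f\|_{L^2(0,1;H^{-\alpha})}<\varepsilon$, and a bounded weak solution $\theta\in L^2(0,1;H^\alpha(\T^2))$ of \eqref{sqg-intro} such that $\theta$ is smooth on $[0,T_*)$, vanishes on $[T_*,1]$, and
\begin{equation}\label{defect}
\frac12\|\theta(t)\|_2^2+\int_s^t\|\Lambda^\alpha\theta\|_2^2\,dt'=\frac12\|\theta(s)\|_2^2+\int_s^t\langle f,\theta\rangle\,dt'-\pi^2
\end{equation}
whenever $0\le s<T_*\le t\le1$.
\end{theorem}
\begin{proof}
We place the functions of \lem{l:cascade}, for $n\ge n_0$, on consecutive time intervals $[t_n,t_{n+1}]$ with $t_{n_0}=0$. Let $T_*=\lim t_n$. On $[0,T_*)$ we define $f$ by \eqref{sqg-intro}, and we extend $\theta$ and $f$ by zero. Summing \eqref{cost} we obtain
\[
\int_0^{T_*}\big(\|\theta\|_{H^\alpha}^2+\|f\|_{H^{-\alpha}}^2\big)\,dt\lesssim\sum_{n\ge n_0}2^{-\delta n/2}.
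\]
So the force is small and $T_*<1$ if $n_0$ is large. The function $\theta$ is bounded and its lowest frequency tends to infinity as $t\to T_*$. Hence $\theta(t)\to0$ weakly in $L^2$, and the equation holds across $T_*$ in the sense of distributions. The energy equality holds on $[s,t_n]$, and $\frac12\|\theta(t_n)\|_2^2=\pi^2$. Letting $n\to\infty$ we obtain \eqref{defect}.
\end{proof}

This solution satisfies the energy inequality between any two times. The reversed function $\tilde\theta(t)=-\theta(T_*-t)$ is also a weak solution, with a force that obeys the same bound. It starts from zero, while $\|\tilde\theta(t)\|_2^2=2\pi^2$ along a sequence $t\to0$. Thus, for $\alpha<1/2$ the energy inequality and strong continuity at the initial time can fail as well.

\subsection{Remarks on the remaining cases}

Our results leave a gap between the Osgood condition and the supercritical powers. It contains the symbols $|\xi|/\log^a|\xi|$ with $a>1$. There the proof of \lem{l:quiet} produces no quiet scales, while the construction of \lem{l:cascade} needs a power to spare. We do not know whether the energy equality holds in this range. \thm{t:sharp} also does not decide whether it can fail for the supercritical equation without force.

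\end{document}
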